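\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\setlist{nosep,topsep=1ex}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\epsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}

\title{Memory Reallocation with Near-Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Memory Reallocation problem}, objects of arbitrary sizes arrive and depart online, and must be kept in disjoint intervals of a memory that is never more than a $1-\eps$ fraction full. The \emph{overhead} of an update is the volume moved per unit of size inserted or deleted. Jin (2026) showed that the optimal worst-case expected overhead lies between $\Omega(\log\eps^{-1})$ and $O(\log^4\eps^{-1}\cdot(\log\log\eps^{-1})^2)$.

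We give an allocator with worst-case expected overhead $\log\eps^{-1}\cdot(\log\log\eps^{-1})^{O(1)}$, for all object sizes. This matches the lower bound up to a power of $\log\log\eps^{-1}$. The saving comes from the growth of subset sums: the prices of transporting free space in ever larger batches form a telescoping series.
\end{abstract}

\section{Introduction}

An \textbf{\emph{allocator}} manages $M$ memory slots and a set $X$ of \textbf{\emph{objects}}, which changes by online insertions and deletions. Each object $x$ must occupy $\mu(x)$ consecutive slots of its own. The total size $\mu(X)$ is promised to stay at most $(1-\eps)M$, and $1-\eps$ is called the \textbf{\emph{load factor}}. The allocator may move objects. The \textbf{\emph{cost}} of an update is the total size of the objects moved, inserted or deleted, and its \textbf{\emph{overhead}} is the cost divided by the size of the updated object.

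A randomized allocator has \textbf{\emph{worst-case expected overhead}} $f(\eps)$ if, for all $M$ and all update sequences fixed in advance, each individual update has expected overhead at most $f(\eps)$. It is \textbf{\emph{resizable}} if it always keeps the objects inside $[0,\mu(X)+\eps M)$.

\paragraph*{Previous results.}
An averaging argument gives overhead $O(\eps^{-1})$. Kuszmaul \cite{Kus} obtained $O(\log\eps^{-1})$ for objects of size at most $\eps^4M$. For arbitrary sizes, Farach-Colton, Kuszmaul, Sheffield and Westover \cite{FKSW} obtained $\eps^{-1/2}(\log\eps^{-1})^{O(1)}$. Jin \cite{Jin} then used the sunflower lemma to group objects into bundles of equal size, and reached $O(\log^4\eps^{-1}\cdot(\log\log\eps^{-1})^2)$. This is the best bound we are aware of. A better sunflower lemma would affect only its $\log\log$ factor.

In the other direction, every allocator has worst-case expected overhead $\Omega(\log\eps^{-1})$ \cite[Theorem 1.3]{Jin}. Jin asked for this gap to be narrowed, and conjectured that the answer is nearer to the lower bound.

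\subsection{Our results}

We confirm the conjecture: the correct exponent of $\log\eps^{-1}$ is $1$.

\begin{theorem}\label{thm:main}
There is a randomized resizable allocator for load factor $1-\eps$ whose worst-case expected overhead against an oblivious adversary is $\log\eps^{-1}\cdot(\log\log\eps^{-1})^{O(1)}$.
\end{theorem}

We deduce this from a result that needs no free space. An allocator is \emph{gapless} if the objects always occupy exactly $[0,\mu(X))$.

\begin{theorem}\label{thm:full}
Suppose that all sizes are integers and that $\mu(X)<2^L$ at all times. Then there is a gapless allocator with worst-case expected overhead $L(\log L)^{O(1)}$.
\end{theorem}

We do not attain $O(\log\eps^{-1})$ exactly, and we have not optimized the power of $\log\log\eps^{-1}$. As in \cite{Jin}, only movement is charged, not computation.

\subsection{Technical overview}

In a gapless allocation, a deletion leaves a \emph{hole} that must be transported to the right end of memory. If we exchange two sets of objects whose total sizes differ by $z$, then a hole of length $z$ jumps from one place to the other. For a typical deleted object, two random samples of roughly $L$ objects contain such a pair of sets (Lemma~\ref{lem:kit}). But the exchange uses up the samples, and conveying fresh ones to the right end costs about $L$ at each of $L$ distance scales. We avoid this product as follows.

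\paragraph*{Merged holes are cheaper.}
Let $\Phi_T$ be, roughly, the logarithm of the number of subset sums up to $T$. A hole left by objects of total size $T$ can be moved by rearranging a volume of about $T(1+\Phi_{2T}-\Phi_T)$ (Lemma~\ref{lem:design}). The increments of $\Phi$ add up to at most $L$. So a band of $\ell$ distance scales can be served at price $O(L/\ell)$ per scale, provided that the objects lie about $\ell$ scales below the band.

\paragraph*{Exchanges can be undone.}
A \emph{network} collects holes far from the right end, merges them, and delivers them at this price. When it is full, we undo all its exchanges and pass its holes to a larger network. The smaller network is then ready for reuse. The bands can double in length, so a hole visits only $O(\log L)$ networks.

The objects themselves are stored in \emph{levels} of geometrically growing volume. The last stop of a hole is the \emph{vault} of its level. The vault can absorb the loss of nearly a $1/L$ fraction of the level, even if this wipes out all objects of one order of magnitude. After such a loss we can afford to rebuild the level.

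\paragraph*{Atypical objects are peeled.}
Exchanges can fail, for instance for the only object of odd size. Removing such objects lowers a bounded potential function, so there are few of them, and we move them to smaller levels in advance. Doing this in stages makes the bound hold for every update, and not just on average.

\subsection{Related works}

The reallocation model goes back to Naor and Teague \cite{NT} and Bender et al.\ \cite{BFFFG}. Allocation without moves is treated in \cite{BCFKKW}. From \cite{FKSW,Jin} we take geometrically growing levels, randomly started counters, and the use of subset sums to fill holes. Jin's allocator also serves as a subroutine, in places where its extra logarithms are harmless. The subadditivity used in Lemma~\ref{lem:sample} is the classical tool of Erd\H{o}s and Heilbronn \cite{EH}. Our staged peeling is modeled on worst-case expander pruning \cite{NSW}.

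\subsection*{Paper organization}
Sections~\ref{sec:prelim} and~\ref{sec:comb} contain preliminaries and three lemmas on subset sums. Section~\ref{sec:part} decides which structure each object belongs to. Section~\ref{sec:layout} lays the structures out in memory and bounds the overhead. Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notations.}
Logarithms are binary. We may assume that $L$ is a sufficiently large power of two. Let $R$ be the power of two in $[\log^2L,2\log^2L)$, and put
\[
h=R^2,\quad \kappa=R^3,\quad A=LR^4,\quad K=LR^8,\quad P=L^{20},\quad G=\log L,\quad \delta=1/100.
\]
The notation $\tO$ hides powers of $\log L$ only. Thus $A,K=\tO(L)$, while $P^{G}=2^{o(h)}$. The abbreviation \emph{w.h.p.} means with probability $1-2^{-\omega(L)}$, which permits union bounds over $2^{O(L)}$ events.

The \emph{volume} $\mu(Y)$ of a set is its total size, and $\Sigma(Y)$ is the set of volumes of its subsets. An object has \emph{scale} $i$ if its size is in $(2^{i-1},2^i]$, and $Y^{(i)}$ is the part of $Y$ of scale $i$. A \emph{signed sum} is an expression $\sum_k\pm\mu(x_k)$, with repetitions allowed. Its \emph{weight} is $\sum_k\mu(x_k)$.

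A \emph{$p$-sample} $Z_p$ contains each element of $Z$ independently with probability $p$. \emph{Disjoint samples} are the contents of distinct bins when the elements are thrown into bins independently. Increasing functions of disjoint sets of bins are negatively associated, so their sums obey the Chernoff--Hoeffding bounds \cite{DR}. These bounds also hold for sampling without replacement \cite{Hoe}.

\paragraph*{Holes.}
A gapless allocation is just an ordering of the objects. During an update we let the ordering contain \emph{holes}, which are placeholders with an integer length, possibly negative. The address of an object is the total length of everything before it. Each of our steps either rewrites a suffix, or rewrites a few intervals while preserving the total length of each, holes included. Other objects keep their addresses, so we charge only the volume of the objects in the rewritten intervals.

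Thus taking an object out leaves a hole, holes at the same place can be merged or split, and \emph{carrying} a hole across some objects costs their volume. A hole at the right end can be created or discarded for free. No holes remain when an update ends.

\paragraph*{Segments.}
Memory is divided into \emph{segments}. Each has a \emph{budget}, which bounds its volume, and they are sorted by decreasing budget. For every $c$, only $\tO(1)$ budgets will lie in $[c,2c]$; we verify this in Section~\ref{sec:cost}. Hence it costs $\tO(c)$ to rewrite all segments of budget at most $c$, or to carry a hole from one of them to the right end.

\paragraph*{Jin's allocator.}
The following is the allocator of \cite[Lemma 4.1]{Jin}, together with Property~2 there. We run it with $\eps=2^{-L}$, so that its rounding step changes no size.

\begin{proposition}[\cite{Jin}]\label{prop:jin}
Let $u\ge1/2$ be a power of two and let $2\le k=O(L)$. Suppose that sizes are integers in $(u,2^L)$ and the live volume is at most $2^{k-1}u$. There is a gapless allocator that stores the objects in consecutive parts $k-1,\dots,0$, where part $j$ has volume $O(2^ju\,k^2L\log^2L)$. An update of size $y$ swaps at most one pair of intervals of equal length $O(Ly)$, each inside a part. It then rewrites parts $j,\dots,0$, where each value of $j$ has probability at most $y/(2^ju)$.
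\end{proposition}

We make each part a segment. The expected overhead is then $\tO(k^3L)$.

\section{Combinatorial lemmas}\label{sec:comb}

Let $f(W)=\log|\Sigma(W)|$, and let $\eta(W)$ be the entropy of the volume of a uniformly random subset of $W$. Put $f_p(Z)=\Ex f(Z_p)$ and $\eta_p(Z)=\Ex\,\eta(Z_p)$. On sets of volume less than $2^L$, all these functions are increasing and take values in $[0,L]$.

The first lemma moves the hole of a single object.

\begin{lemma}\label{lem:kit}
Suppose that $x\in Z$ and $\eta_{2q}(Z)-\eta_{2q}(Z\setminus\{x\})\le2q\delta$. If $S,S'$ are disjoint $q$-samples of $Z\setminus\{x\}$, then $\mu(x)\in\Sigma(S')-\Sigma(S)$ with probability at least $1-2\delta$.
\end{lemma}
\begin{proof}
Let $W=S\cup S'$. The hypothesis says that $\Ex[\eta(W\cup\{x\})-\eta(W)]\le\delta$. Given $W$, the set $S$ is a uniform subset of $W$. The entropy difference is therefore the mutual information between an independent fair bit $\xi$ and $\mu(S)+\xi\mu(x)$. This sum reveals $\xi$ whenever it lies outside $\Sigma(W)$. So the information is at least $\frac12\Pr[\mu(S)+\mu(x)\notin\Sigma(W)\mid W]$. Finally, $\mu(S)+\mu(x)\in\Sigma(W)$ is equivalent to $\mu(x)\in\Sigma(S')-\Sigma(S)$.
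\end{proof}

Larger holes are moved by wires. A \emph{wire} is a set $W$ split into an inner and an outer part, where the initial inner volume $s$ is drawn uniformly from $\Sigma(W)$, independently for different wires. The wire \emph{accepts} $z$ if $s+z\in\Sigma(W)$. This fails with probability
\[
e_W(z)=|(\Sigma(W)+z)\setminus\Sigma(W)|\,/\,|\Sigma(W)|.
\]
The function $e_W$ is even and subadditive, by the triangle inequality for symmetric differences. If $W+z$ denotes $W$ with one extra object of size $|z|$, then
\begin{equation}\label{eq:e}
e_W(z)\le f(W+z)-f(W)=\log(1+e_W(z))\le2e_W(z).
\end{equation}

Randomly sampled wires keep working after some of their objects are lost.

\begin{lemma}\label{lem:sample}
Suppose that $T\le 2^L$ and $f_p(Z)-f_p(Z\setminus Y)\le\delta p\mu(Y)/T$ for all $Y\subseteq Z$. Fix $D\subseteq Z$ with $\mu(D)\le T/p$, and take $k\ge P$ disjoint $p$-samples of $Z$ as wires. W.h.p., for every signed sum $z$ over $Z$ of weight at most $T$, at least $3k/4$ wires satisfy $s+z\in\Sigma(W\setminus D)$.
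\end{lemma}
\begin{proof}
Let $y\in Z$ have size $m$. We have $e_W(m)\le e_{W\setminus\{y\}}(m)$. Indeed, if $y\in W$ and $\Sigma_0=\Sigma(W\setminus\{y\})$, then $(\Sigma(W)+m)\setminus\Sigma(W)$ is contained in $(\Sigma_0+2m)\setminus(\Sigma_0+m)$. By \eqref{eq:e},
\[
\Ex\,e_W(m)\le\bigl(f_p(Z)-f_p(Z\setminus\{y\})\bigr)/p\le\delta m/T.
\]
Subadditivity gives $\Ex\,e_W(z)\le\delta$. By \eqref{eq:e} and the hypothesis for $Y=D$, the quantity $\Delta=f(W+z)-f(W\setminus D)$ has mean at most $3\delta$.

Given $W$, the wire fails with probability at most $e_W(z)+1-|\Sigma(W\setminus D)|/|\Sigma(W)|\le\Delta$. Both terms of $\Delta$ are increasing in $W$ and lie in $[0,L+1]$. So w.h.p.\ the average of $\Delta$ over the wires is at most $5\delta$. Apply Hoeffding's bound to the independent choices of $s$, and take a union bound over the values of $z$.
\end{proof}

Carefully chosen wires can be much smaller. Define
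\[
\Phi_T(Z)=\max_{W\subseteq Z}\bigl(f(W)-\delta\mu(W)/T\bigr).
\]
This is increasing in both $Z$ and $T$, and lies in $[0,L]$.

\begin{lemma}\label{lem:design}
Let $\T$ consist of at most $L$ consecutive powers of two, and put $d=4L/(\delta|\T|)$. Suppose that $\Phi_T(Z)-\Phi_T(Z\setminus Y)\le\delta$ whenever $T\in\T$ and $\mu(Y)\le Q$. Then for some $T\in\T$ there are $\lceil Q/(dT)\rceil$ disjoint sets $W\subseteq Z$, each satisfying
\[
\mu(W)\le dT,\qquad e_W(\mu(Y))\le2\delta\quad\text{for all }Y\subseteq Z\setminus W\text{ with }\mu(Y)\le T.
\]
\end{lemma}
\begin{proof}
By telescoping, some $T\in\T$ has $\Phi_{2T}(Z)-\Phi_T(Z)\le L/|\T|$. Repeatedly choose a maximizer $W$ of $f(W)-\delta\mu(W)/T$ among the unused objects. While the used volume is at most $Q$, its value is at least $\Phi_T(Z)-\delta$. Therefore
\[
\Phi_{2T}(Z)\ge\Phi_T(Z)-\delta+\delta\mu(W)/(2T),
\]
which gives $\mu(W)\le dT$. So we can continue for the stated number of rounds. Since $W\cup Y$ competes in the definition of $\Phi_T(Z)$, we also have $f(W\cup Y)\le f(W)+2\delta$. Now use \eqref{eq:e} and $f(W+\mu(Y))\le f(W\cup Y)$.
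\end{proof}

\section{The allocator: partitioning the objects}\label{sec:part}

We first reduce to integer sizes, as in \cite{Jin}.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:full}]
We may allow real addresses, since rounding them down preserves disjointness \cite[Observation 2.2]{Jin}. By \cite[Section 4.2]{FKSW}, a resizable allocator for sizes at least $\eps^5M$ can be combined with that of \cite{Kus} into a resizable allocator for all sizes. This changes $\eps$ and the worst-case expected overhead by constant factors, and adds $O(\log\eps^{-1})$ to the latter.

For sizes at least $\eps^5M$, round up to multiples of $\eps^6M$. Sizes grow by a factor of at most $1+\eps$, so a gapless allocation of the rounded objects is resizable. Apply Theorem~\ref{thm:full} with $L=O(\log\eps^{-1})$.
\end{proof}

It remains to prove Theorem~\ref{thm:full}. This section maintains a partition of the objects, whose evolution we call the \emph{history}. The history never depends on the layout in Section~\ref{sec:layout} or on the random choices made there.

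\subsection{Basic definitions}

\paragraph*{Levels and classes.}
Each live object belongs to exactly one of the following:
\begin{itemize}
\item a \emph{level} $X_t$, where $4h\le t\le L$, which may contain only scales $i\le t-4h$;
\item the \emph{buffer} $\J_i$ of its scale $i$;
\item a wire of a network, as defined below.
\end{itemize}
For $0\le i\le t-4h$, the set $X_t^{(i)}$ is the \emph{class} $(i,t)$. There are at most $L^2$ classes.

When discussing level $t$ we write $V=2^t$. The level is created from a set $S$ with $\mu(S)\le V$. Let $v_i$ be the least power of two that is at least both $\mu(S^{(i)})$ and $V/(t-4h+1)$. Then $v_i\ge V/L$ and $V\le\sum_iv_i\le4V$. For the life of the level we fix
\[
n_i=\frac{v_i}{K2^i},\qquad q_i=\frac1{8Rn_i},\qquad t^-=h\lfloor t/h\rfloor-h,\qquad U_g=\frac{2^{t^-}}{P^g},\qquad p_g=\frac{AU_{g+1}}{V}.
\]
Every object of the level has size at most $2^{-h}U_{G+2}$.

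\paragraph*{Routes and networks.}
For class $(i,t)$ we cut $[i,t^-]$ into \emph{bands} $[a_k,a_{k+1}]$. Put $a_0=i$ and $a_1=i+4\log P$, and let $a_2$ be the least multiple of $h$ with $a_2\ge i+2h$. Cut $[a_2,t^-]$ into the maximal dyadic intervals $[a,b]$ that satisfy $2(b-a)\le a-i$. These have length at least $h$. By maximality, one of length $\ell$ lies within $O(\ell)$ of $i$, $a_2$ or $t^-$. So there are $O(1)$ bands of each length and $O(\log L)$ in all.

There is one \emph{network} for each triple $(k,a,b)$ such that $[a,b]$ is band number $k$ of some class. It has \emph{index} $k$ and serves all such classes. The networks serving a class, in order of index, form its \emph{route}. There are $O(L)$ networks. Each has a \emph{unit} $U$ and a set $\T$:
\[
\begin{array}{lll}
\text{index }0: & U=2^i, & \T=\{2^i\};\\
\text{index }1: & U=2^a/P, & \T=\{2^i\};\\
\text{index}\ge2: & U=2^a/P, & \T=\{2^j: a-2\ell\le j<a-\ell\},\text{ where }\ell=b-a.
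\end{array}
\]
In the first two cases $a$ determines $i$. Put $d=4L/(\delta|\T|)$ and $Q=2^bP^{20}$. For every $T\in\T$, the objects served have size at most $T$, and $U\ge P^2T$ unless the index is $0$. The purpose of these choices is that
\begin{equation}\label{eq:tel}
d\log(2^b/U)=\tO(L).
\end{equation}

\paragraph*{Pruners.}
Let $F$ be an increasing set function with values in $[0,B]$, and let $\theta\ge1$. A set $Z$ is a \emph{$\theta$-core} if $F(Z)-F(Z\setminus Y)\le\theta\mu(Y)$ for all $Y\subseteq Z$. To \emph{$\theta$-peel} a set, remove violating subsets $Y$ until none is left. The volume peeled is at most the drop in $F$.

Each level and each network has a \emph{pruner}, which peels a \emph{population}. The population of a level is $X_t$, and that of a network is the union of its classes. Their potentials are
\[
F_{\rm level}(Z)=\sum_i\frac{2^i}{\delta q_i}\,\eta_{2q_i}(Z^{(i)})+\frac{2V}{\delta A}\sum_{g=1}^{G+1}f_{p_g}(Z),
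\qquad
F_{\rm network}(Z)=\frac{2Q}{\delta}\sum_{T\in\T}\Phi_T(Z).
\]
All summands are increasing. So a $2$-core $Z$ for a level satisfies the hypothesis of Lemma~\ref{lem:kit} for $Z^{(i)}$, $q=q_i$ and every $x\in Z^{(i)}$. It also satisfies that of Lemma~\ref{lem:sample} for $p=p_g$ and $T=U_{g+1}$. A $2$-core for a network satisfies the hypothesis of Lemma~\ref{lem:design}.

The potentials are at most $O(RLV/K+GLV/A)$ and $O(QL^2)$, which justifies the bounds $B$ in the following table. The table also defines three more parameters.
\[
\begin{array}{l|cccc}
 & \text{height} & B & 2^{\beta}\ (\text{check}) & 2^{\rho}\ (\text{reset})\\\hline
\text{level} & t & V/\kappa & V/P & V\\
\text{network} & b & 2^bP^{21} & 2^bP^4 & 2^bP^{22}
\end{array}
\]
Two pruners that share a class have heights at least $h$ apart. Any interval of length $O(\log L)$ contains the heights of $O(h)$ pruners.

\paragraph*{Ticks and alarms.}
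A clock starts at a uniform point of $[0,2^{2L})$ and advances by the size of each update. For a power of two $H\le2^{2L}$, an update is an \emph{$H$-tick} if the clock passes a multiple of $H$. For an update of $x$ this has probability at most $\mu(x)/H$.

We also need to count deletions from a population that depends on the count itself. For this we use alarms. An \emph{alarm} of period $H$ is fed, at each update, a weight $y\le\min(\mu(x),H/8)$ that may depend on the past. Let $w$ be the total weight since it last fired, including $y$. It fires
\begin{enumerate}[label=(\roman*)]
\item with probability $\min(1,Ry/H)$, if $w\ge H/4$;
\item at an $(H/4)$-tick, if $w\ge H/2$;
\item at every $L^3H$-tick.
\end{enumerate}

\begin{lemma}\label{lem:alarm}
We always have $w\le H$. At a fixed update the alarm fires with probability $O\bigl(R\,\Ex[y]/H+\mu(x)/(L^3H)\bigr)$.
\end{lemma}
\begin{proof}
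After each $(H/4)$-tick $w<H/2$, and at most $H/4+H/8$ is added up to and including the next one. For the probability, only rule (ii) needs an argument. Fix the clock. Since the last $L^3H$-tick the count has restarted $O(L^3)$ times. After each restart, $w$ reaches $H/2$ without a firing by rule (i) with probability at most $e^{-R/4}$. So rule (ii) contributes $O(L^3e^{-R/4}\mu(x)/H)$.
\end{proof}

A pruner has \emph{stages} $k=1,\dots,m$, where $m=\log(BP/2^\beta)=O(\log L)$. Stage $k$ has threshold $\theta_k=1+k/(m+1)$ and an alarm of period $H_k=B/2^k$, which is attached to step $\log(\kappa H_k)$ of the procedure below. Level $t$ has one more alarm, of period $V/(KR)$, attached to step $t$. When the adversary deletes $x$ from a population, all alarms of that pruner are fed $\mu(x)$. Nothing else feeds them.

\subsection{Implementation}

An update first feeds the alarms. It then discards the deleted object, or puts the inserted object in a temporary \emph{pool}. Let $j^*$ be the largest $j\le L$ such that the update is a $(2^j/\kappa)$-tick or an alarm attached to step $j$ fires. Empty into the pool all levels $t\le j^*$ and all buffers $\J_i$ with $i\le j^*-4h$. Then, for $j=j^*,\dots,0$, execute \emph{step $j$}:
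\begin{enumerate}
\item Each network with $\rho=j$ is \emph{reset}: it $1$-peels its population. Each stage attached to $j$ whose alarm fired peels at its threshold. Each pruner with $\beta=j$ performs a \emph{check}: it $2$-peels its population. All peeled objects join the pool.
\item Each network with $\beta=j$ is \emph{renewed}. It releases its old wires into the pool and applies Lemma~\ref{lem:design} to its population, obtaining $T$ and a family of sets. It withdraws from the levels a uniformly random sequence of $N$ of these sets as its new wires. Here $N$ is the number required in Section~\ref{sec:net}, and $NdT\le2^bP$.
\item Pool objects of scale $i>j-4h$ go to their buffers.
\item If $j\ge4h$, level $j$ is created from the pool. We $1$-peel the pool, let $X_j$ be the resulting core, and leave the rest in the pool. This counts as the reset of level $j$.
\end{enumerate}
We regard all steps as having been executed at time zero, on empty sets. An object is \emph{removed} from a level if it is deleted, peeled or withdrawn after the level is created and before the level is emptied.

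\subsection{Invariants}

\begin{lemma}\label{lem:inv}
The following hold for all outcomes of the random choices.
\begin{enumerate}[label=(\alph*)]
\item A stage of period $H$ peels volume $O(H\log L)$. A check peels $O(2^\beta\log L/P)$.
\item The objects removed from a level during its life have volume at most $V/K$.
\item Consider the time from an execution of step $j$ to the start of the next update with $j^*\ge j$. The volume inserted, deleted, peeled in part 1 of a step, withdrawn or released in this time is at most $2^j/8$.
\item Level $t$ is created from a pool of volume at most $2^t$, and $\mu(\J_i)\le2^{i+4h}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction on time, we may assume that all existing potentials are bounded by their $B$. Define the \emph{length} of a run of consecutive updates as the total size of all but the first and last. In a run of length $W$, an alarm of period $H$ that is fed total weight $w'$ fires
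\begin{equation}\label{eq:fire}
O\bigl(1+w'/H+W/(L^3H)\bigr)
\end{equation}
times. There are $O(L\log L)$ alarms, and those attached to steps $j$ or higher have period at least $2^j/L^2$. Hence
\begin{equation}\label{eq:freq}
\text{step $j$ is executed at most $L^4(1+W/2^j)$ times in the run.}
\end{equation}
The population of a network grows only just before a reset, so it peels at most $B$ from one reset to the next. By \eqref{eq:freq}, its peels and withdrawals in the run total at most
\begin{equation}\label{eq:slow}
L^5(B+W/P).
\end{equation}

(a) Stage $1$ peels at most $B=2H_1$. Consider stage $k\ge2$, treating the check as stage $m+1$. Go back to this pruner's last peel at a threshold at most $\theta_{k-1}$, resets included. No object has joined the population since then, and no higher pruner has taken one from it, because either event is followed by a reset before this pruner does anything else.

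The run since then has length at most $L^3H_{k-1}$, and the adversary has deleted $O(H_{k-1})$ from the population. Lower networks have taken at most $H_{k-1}$, by \eqref{eq:slow} and the separation of heights. By \eqref{eq:freq}, the same bound holds for a network's own withdrawals. Let $e=O(H_{k-1})$ be the total of these losses. Let $y$ be the volume that this pruner has peeled since then, including the present peel. These peels had thresholds at least $\theta_k$, and we started from a $\theta_{k-1}$-core. Thus
\[
\theta_ky\le\text{drop in }F\le\theta_{k-1}(e+y),
\]
and so $y\le2(m+1)e$.

(b) Repeat this argument from the creation of the level, using thresholds $1$ and $\theta_1$ and the alarm of period $V/(KR)$. It gives $e+y=O(V\log L/(KR))\le V/K$.

(c) Only steps below $j$ are executed in this time, and the updates made in it have total size at most $W=2^j/\kappa$. The stages involved have periods below $W$. There are $O(h)$ stages of each period, and a deletion feeds $O(\log^2L)$ alarms. By \eqref{eq:fire} and (a), the stages peel $O(hW\log L)=o(2^j)$. A network reset, check or renewal at step $j'<j$ handles volume $O(2^{j'}\log L/P)$. By \eqref{eq:freq}, these also total $o(2^j)$.

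(d) Just after step $j\ge4h$, the pool has volume at most $2^j/\kappa$. The levels below $j$ and the buffers with $i\le j-4h$ are empty. Now apply (c) with $j=t+1$ or $j=i+4h$. If this $j$ exceeds $L$, the claim is trivial.
\end{proof}

\section{The allocator: laying out the objects}\label{sec:layout}

We store $\J_i$ by Proposition~\ref{prop:jin}, with $u=2^{i-1}$ and $k=4h+2$, and cap its budgets at $2^{i+4h}$. Its overhead is $\tO(L)$. Whenever it is emptied, we start a new copy, simulate the insertions of that update, and write down only the result. One further copy $\J_*$, with $u=1/2$ and $k=L+2$, has overhead $\tO(L^4)$ and is rarely used.

If a prescribed exchange is ever impossible, we skip it and carry all leftover holes to the right end. So the allocation is always valid. We will show that w.h.p.\ this does not happen.

\subsection{Sites and links}\label{sec:link}

Fix a class $(i,t)$. It has at most $2n_i$ \emph{sites}, which are intervals of memory, arranged in \emph{groups} of $L$. Sections~\ref{sec:net} and~\ref{sec:vault} say where they are. Exactly $n_i$ of them are \emph{base sites}. Every site contains $R$ \emph{fast kits} and $R$ \emph{slow kits}.

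When the level is created, its objects are assigned independently. An object of scale $i$ joins any given kit of its class with probability $q_i$. It joins any given vault wire of generation $g$ with probability $p_g$ (Section~\ref{sec:vault}). With the remaining probability it is stored in a uniformly random base site.

The site to which an object is assigned is its \emph{home}. An object in a vault wire has two possible homes, one for each side of the wire. A given site will be a possible home of a given object with probability $O(1/n_i)$. The class has at most $2Kn_i$ objects, so w.h.p.\ each kit has at most $K/R$ objects and each site has volume $O(K2^i)$. This stays true when kits exchange objects in pairs. Each group will lie in an interval of volume $\tO(L^2)2^i$.

\paragraph*{Links.}
A \emph{link} for an object $x$ moves a hole of length $\mu(x)$ from one site to another. It takes two unused kits and exchanges subsets of them whose volumes differ by $\mu(x)$. If possible, it uses fast kits of the two sites, at cost $O(K2^i)$. Otherwise it uses slow kits of the two groups and carries the hole within each group, at cost $\tO(L^2)2^i$. If the two groups coincide, it just carries the hole. \emph{Cancelling} a link reverses it and frees its kits. To remove an object whose kit is in use, we cancel the link, take the object out, and establish the link again.

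\paragraph*{Tickets.}
A removed object leaves a hole at its home, and we open a \emph{ticket} for it. An open ticket is held by a network on its route or by the vault. The holder links the home to a \emph{target} site and disposes of the hole from there. The rules below have three properties.
\begin{enumerate}[label=(T\arabic*)]
\item Tickets only move forward along the route, and then to the vault. A network renewed in an update gives up all its tickets and receives none in that update.
\item The vault holds fewer than $n_i$ tickets of the class. It closes them all at once, together with any that are just arriving. This is called a \emph{flush}.
\item A site is the target of at most one ticket at a time. Holders and targets are independent of the random assignment above.
\end{enumerate}
Besides ticket links there are \emph{twin links} (Section~\ref{sec:net}). They are made for objects withdrawn by a network, last at most until its next renewal, and use slow kits in its sites. W.h.p.\ each group has fewer than $RL/16$ of them.

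\begin{lemma}\label{lem:link}
Fix the history and the holders and targets of all tickets. W.h.p.\ every link can be established. Establishing or cancelling a given ticket link, or removing a given object, has expected cost $\tO(L)2^i$.
\end{lemma}
\begin{proof}
Call an update \emph{major} if it checks this level. By Lemma~\ref{lem:inv}(c), at most $n_i/2$ objects of the class are removed between a check and the next major update. A major update renews the whole route, so after it all open tickets are in the vault. Thus at most $2n_i$ ticket links exist at a time.

Consider a link for $x$. Let $Z$ be the level just after its last check or creation before $x$ was removed. It is a $2$-core containing $x$. While the link exists, $Z^{(i)}$ has lost at most $2n_i$ objects. Indeed, at most $n_i/2$ are lost before the next major update. If the link exists after that update, then its ticket has been in the vault since then, with no flush. So every further lost object has a ticket in the vault, or was removed after the latest major update.

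Call a pair of kits \emph{good} if the exchange for $x$ can be made using only objects of $Z$ that are not removed during the life of the link. By Lemma~\ref{lem:kit}, a pair is good with probability at least $1-2\delta-2n_i\cdot2q_i\ge0.9$. This event is increasing in the contents of the two kits, so Chernoff bounds apply to disjoint pairs.

Match the slow kits of two distinct groups into $RL$ pairs. W.h.p.\ three quarters of the pairs are good. A group is home to $O(L)$ linked tickets in expectation and is the target of at most $L$. So w.h.p.\ fewer than $RL/4$ of its slow kits are in use. A good unused pair therefore exists.

Match the fast kits of the home and target of a ticket link into $R$ pairs. Only $O(n_i)$ objects have a ticket link at some time in its life. Call the link \emph{bad} if, for a possible home of $x$,
\begin{itemize}
\item the home and target are in the same group, or
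\item fewer than $3R/4$ pairs are good, or
\item one of the two sites is a possible home of at least $R/8$ of those $O(n_i)$ objects.
\end{itemize}
This has probability $2^{-\Omega(R)}$. A link that is not bad always finds fast kits, which bounds its expected cost.

Finally, suppose that removing $y$ makes us establish a link again. For each of the at most $2n_i$ ticket links that outlast the removal, define badness with $y$ omitted from the last condition. A link that is not bad still finds fast kits, and badness is now independent of the assignment of $y$. With probability $O(L/n_i)$, the object $y$ lies in a group that the link might use. So it disturbs a bad link with probability $O(L)2^{-\Omega(R)}$. It disturbs a twin link only if it lies in a site of a network, and these form a $2^{-\Omega(h)}$ fraction of all sites (Section~\ref{sec:net}).
\end{proof}

\subsection{Cables and pipes}

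A \emph{cable} of capacity $c$ and grain $T$ consists of $Rc/T$ wires. Their inner parts are stored in one interval, the \emph{inner end}, and their outer parts in another, the \emph{outer end}. If we re-split the wires so that the inner end gains volume $z$, a hole of length $z$ moves from the inner end to the outer end. The \emph{load} of a cable is the signed sum that it has currently moved. Its weight will be at most $c$.

A \emph{pipe} of unit $U$ and height $J$ has cables $0,\dots,J$ of capacities $U,2U,\dots,2^JU$, and a counter modulo $2^J$ with a uniform initial value. To \emph{push} a hole, given as a signed sum of weight at most $U$, increment the counter and take the largest $j\le J$ such that $2^j$ divides it. Unload cables $0,\dots,j-1$, and add their loads and the new hole to cable $j$. The net effect is to move the new hole through the pipe.

A given $j$ has probability at most $2^{-j}$. A cable $j<J$ is unloaded between any two loadings, so it holds at most $2^j$ pushes. Cable $J$ holds at most everything pushed so far.

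A \emph{pipe tree} is a rooted binary tree with a pipe at each node. The inner ends of this pipe lie in the node's \emph{port}, and its outer ends lie in the parent's port. A port is an interval in which the ends are sorted by capacity, and its \emph{head} is its boundary on the small side. The outer ends at the root are separate segments.

A hole at the head of a leaf is pushed from head to head, and from the root to the right end of memory. Suppose that ends of capacity $c$ have volume $O(\lambda c)$ and can be re-split at that cost. Then a push with value $j$ costs $\tO(\lambda2^jU)$, so the expected cost at each node is
\begin{equation}\label{eq:push}
\tO\bigl(\lambda U(J+1)\bigr).
\end{equation}

\subsection{Networks}\label{sec:net}

\paragraph*{Layout.}
All cables of a network use the wires and the grain $T$ from its last renewal. The network has a balanced pipe tree with one leaf for each of its classes. Every pipe has unit $U$ and height $\log(2^b/U)$.

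For each class $(i,t)$ there are $2^b/U$ consecutive \emph{windows} of $U/2^i$ sites. Each window is followed by the inner end of its own cable of capacity $U$. The outer ends of these cables form a \emph{row}, in the same order.

The port of the class's leaf travels along the row. It starts in front of the row. A push with value $j$ first moves ends $0,\dots,j$ of the port to just before the current entry of the row, with the smallest nearest. End $j$ is separated from the current entry only by smaller ends and at most $2^j$ entries. So \eqref{eq:push} still applies.

The cables have total capacity $O(L^22^b)$, so $NdT=O(RdL^22^b)\le2^bP$, as promised. The whole network is one segment of budget $O(2^bP)$, apart from the outer ends at the root and the twins defined below.

\paragraph*{Batches and drains.}
Arriving tickets of a class are divided into \emph{batches} of $U/2^i$, the last possibly smaller. A batch is linked to the sites of the next unused window. Its holes are merged, moved through the window's cable, and pushed up the tree.

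The network counts batches modulo $2^b/U$, from a uniform initial value. When the count reaches zero, the network is \emph{drained}. It undoes all its batches in reverse order, which unloads the cables, cancels the links, and returns the holes to their homes. Pipe counters are not turned back. Each ticket is then handed to the next network on its route, or to its vault. Thus no cable or supply of windows is ever exceeded.

Every ticket that a network holds is for an object that was in its population just after the last renewal, by (T1). So Lemma~\ref{lem:design} applies to sets of such objects.

\paragraph*{Networks of positive index.}
Here a cable has at least $P^2$ wires. W.h.p., every value $\mu(Y)$ with $Y$ a set of such objects and $\mu(Y)\le T$ is accepted by half the wires of each cable. A load can be cut into at most $3c/T$ such sets, and we assign them greedily to distinct wires. So every load is feasible.

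The adversary may delete objects in the wires. We continue to treat these as present, and make up their volume as follows. Each end of a cable contains $\lceil Rdc/(P2^i)\rceil$ groups of sites of each class $(i,t)$ served. Each of these groups has a \emph{twin} group, stored in $\J_*$ as a single object. Each wire object picks a random group of its former class at each end, and is stored next to that group.

When a wire object is deleted, a twin link moves its hole from its group to the twin. We delete the twin from $\J_*$ and reinsert it with its new size. When a re-split sends a deleted object to the other end, we cancel its twin link, make one at the other end, and update both twins. This costs $\tO(L^6)2^i$ in expectation.

The adversary deletes volume at most $2^\beta$ between a renewal and the next $(2^\beta/\kappa)$-tick, and these deletions do not depend on the choice of wires. So a random wire loses at most $2^\beta dT/Q=dT/P^{16}$ in expectation. Hence w.h.p.\ each cable loses at most $Rdc/P$. A group then has $O(P)$ wire objects and $O(1)$ deleted ones in expectation. W.h.p.\ it has $O(P)$ wire objects and fewer than $RL/16$ twin links.

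Both the volume of the groups in an end and the expected work on twins in a re-split are $O(Rdc)$. So \eqref{eq:push} holds with $\lambda=Rd$. A class has $O(L2^{b-i})$ sites in the network, twins included. This is $2^{-\Omega(h)}n_i$, because $t\ge b+h$.

\paragraph*{Networks of index zero.}
Here a batch is one ticket, and $2^b=2^iP^4$. If a wire object is deleted, we drain the network and carry the hole to the right end. The ticket for $x$ is \emph{admitted} if no wire object has been deleted since the renewal and half the wires of every cable accept $\mu(x)$. Otherwise it goes straight to the network of index $1$. Loads of admitted tickets are feasible by the same greedy assignment, and again $\lambda=Rd$.

\begin{lemma}\label{lem:rare}
At a fixed update, a fixed object lies in the wires of a given network with probability at most $P^{-18}$. The probability that the deleted object is offered to a network of index $0$ and not admitted is at most $P^{-9}$.
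\end{lemma}
\begin{proof}
Fix the clock. By \eqref{eq:freq}, the current wires come from one of at most $2L^4$ renewals since the last $(2^\beta/\kappa)$-tick. Given the past, each renewal withdraws the object with probability at most $NdT/Q\le P^{-19}$.

For index $0$, the adversary has deleted $O(P^8)$ objects of scale $i$ since that tick. So some current wire has lost an object with probability $O(P^{-10})$. Each of the at most $P^5$ cables has at least $R$ wires, and fails the acceptance test with probability $2^{-\Omega(R)}$.
\end{proof}

\subsection{Vaults}\label{sec:vault}

The vault of level $t$ contains all its sites that do not belong to networks. Its cables are made from the level's own objects, so holes also arise inside their ends. We remove those holes with further cables, and so on. The generations shrink geometrically, and after $G$ of them we can afford to rewrite the last one at every flush.

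\paragraph*{Cells.}
A \emph{cell} of generation $g$ and rate $r$ contains, for each scale $i$, a number $\lceil rv_i/(KU_{g+1})\rceil$ of windows of $U_{g+1}/2^i$ sites. Generation $0$ is a single cell of rate $1$, and its sites are the base sites.

A cable of generation $g\in[1,G+1]$ has grain $U_{g+1}$ and capacity $c\ge U_g$. Its wires are the disjoint $p_g$-samples from Section~\ref{sec:link}, so an object joins the cable with probability $r=RAc/V$. Its two ends are cells of generation $g$ and rate $r$. Each of its objects picks a random site of its class in each end as a possible home.

In every cell $rv_i\ge KU_{g+1}$. So the cell has between $rn_i$ and $2rn_i$ sites of scale $i$, and $\Theta(rV/(KU_{g+1}))$ windows, each of volume $O(KU_{g+1})$.

\paragraph*{Trees.}
For $g<G$, the cables of generation $g+1$ form a pipe tree of unit $U_{g+1}$, whose leaves are the windows of generation $g$. We take a balanced tree over the windows of each cell, in memory order, and then a balanced tree over the cells. A node with $m$ leaves below it has a pipe of height $\lceil\log m\rceil+C_0$, where $C_0$ is a large constant. Since $V/U_{g+1}=2^{O(h)}$, all depths and heights are $O(h)$.

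The ports of a cell's own tree lie inside the cell, between its windows, following an in-order traversal. A leaf's port is next to its window. If a node and its parent lie in the same cell, we omit the top cable of the node's pipe. Whatever would be loaded on it is carried from the node's head to the parent's head instead.

A cell of generation $G$ with $m$ windows has no tree. It has a single cable of generation $G+1$ and capacity $2^{\lceil\log m\rceil+C_0}U_{G+1}$, whose inner end lies in the cell. The outer ends of these cables form one segment. The cell of generation $0$ and all ports outside cells form another.

Let $r_g$ be the total rate of the cells of generation $g$. The next generation has total capacity $O(hr_gV/K)$, so
\[
r_{g+1}=O(hRA/K)\,r_g=O(r_g/R).
\]
Thus $\sum_{g\ge1}r_g=o(1)$. This confirms that a class has at most $2n_i$ sites, and that the assignment probabilities in Section~\ref{sec:link} sum to less than one. The same calculation inside one cell shows that the cells nested directly in it have an $O(1/R)$ fraction of its rate. By downward induction on $g$, a cell has volume $O(rV)$, including everything nested in it. Likewise a subtree with $m$ leaves inside a cell spans volume $O(mKU_{g+1})$.

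The two segments just mentioned therefore have budgets $O(V/L)$ and $O(V)$, and generations $G$ and $G+1$ have total volume $O(V/L)$. Moreover, \eqref{eq:push} holds with $\lambda=RA$. At a node with $m$ leaves, the carry that replaces the top cable costs $O(mKU_{g+1})$ and has probability $O(1/m)$. So pushing a hole from a window of generation $g<G$ to the right end has expected cost $\tO(L)U_{g+1}$.

\paragraph*{Arrivals and flushes.}
Each class counts the tickets arriving at the vault modulo $n_i$, from a uniform initial value. Suppose that $k$ tickets arrive together. If the count does not wrap around, we link them to the next unused base sites. In each window touched, we merge the holes and push the result. The expected cost is $\tO(L)(k2^i+U_1)$.

Otherwise we flush the class. We cancel its links into the vault, and close those tickets and the arriving ones. This leaves a positive hole at each of their homes and a negative hole at each former target. We dispose of these holes as follows.
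\begin{itemize}
\item In a window of generation $g<G$, cut them into signed sums of at most $U_{g+1}/2^i$ terms, and push each one.
\item In a cell of generation $G$, including the inner end of its cable, merge them and add them to the load of that cable.
\item In a twin, update $\J_*$. Carry all remaining holes to the right end.
\end{itemize}
The first item uses at most one incomplete push per window, so it costs $\tO(v_i+L(n_i+k)2^i)$ in expectation. The other two cost $\tO(V/L+2^{t^-}P^2)=\tO(v_i)$. A flush has probability at most $k/n_i$, and $v_i=Kn_i2^i$. Together with Lemma~\ref{lem:link}, this shows that
\begin{equation}\label{eq:vault}
\text{an arrival of $k$ tickets at the vault has expected cost }\tO(L)(k2^i+U_1).
\end{equation}
Here the pushes into a tree may depend on the splits in earlier generations, but not on the counters of that tree. So \eqref{eq:push} applies to each of them.

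\begin{lemma}\label{lem:vault}
W.h.p.\ every re-split requested in a vault is possible.
\end{lemma}
\begin{proof}
Fix the history and a time, and let $D$ be the set removed from the level so far. It is independent of the assignment, and $\mu(D)\le V/K$ by Lemma~\ref{lem:inv}(b). W.h.p.\ the objects of $D$ with a possible home in the windows of a cell of rate $r$ have volume $O(rV/K)$. Each contributes at most one hole at its home. Targets contribute a further weight of at most $2V/K$, all in generation $0$. So a cell of generation $g$ with $m$ windows emits total weight $O(mU_{g+1})$. If $C_0$ is large, no load exceeds its cable's capacity.

Consider a cable of capacity $c$ and grain $T$. Its wires have lost volume $O(RAc/K)\le c$. The inner volume required of them is $\sum s$, plus the new load, minus the volume of the wire objects that were removed while at the inner end.

Call a wire \emph{intact} if $s\in\Sigma(W\setminus D)$. Give every other wire its original split, without $D$. The intact wires must then supply their values $s$ plus a signed sum of weight at most $3c$. Cut this into at most $7c/T$ signed sums $z$ of weight at most $T$.

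Lemma~\ref{lem:sample} applies to the level as it was created, since $\mu(D)\le V/A=T/p_g$. Applied to $0$ and to $z$, it shows that at least half of the $Rc/T$ wires are intact and satisfy $s+z\in\Sigma(W\setminus D)$. So the pieces can be assigned greedily to distinct intact wires.
\end{proof}

\subsection{The overhead}\label{sec:cost}

An update is carried out as follows, once Section~\ref{sec:part} has determined its effect on the partition.
\begin{enumerate}
\item In each network to be renewed, undo all batches, cancel all twin links, and set the tickets aside.
\item Lay out the new levels, the emptied buffers and the renewed networks, dropping the tickets and holes of the emptied levels. Take the removed objects out of their levels, new or old, and open their tickets. Update the other buffers, and handle the deletion of a wire object as in Section~\ref{sec:net}. Do not re-establish a link that part 3 would close at once by a flush.
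\item For each class, hand the new and set-aside tickets to the first network of positive index on the route that was not renewed, or to the vault if there is none. The one exception is the ticket of the object deleted by the adversary, which is first offered to its network of index $0$ if that was not renewed.
\end{enumerate}
Properties (T1)--(T3) follow from these rules. In particular, holders and targets depend only on the history, the wires of index $0$, and the drain and flush counters.

We also owe the bound on budgets. The segments of level $t$ or buffer $\J_i$ number $\tO(1)$, and their budgets are within a factor $2^{O(h)}$ of $2^t$ or $2^i$. A network has $O(1)$ budgets in each interval $[c,2c]$, and has none unless $\log c$ is within $O(\log L)$ of its band. For a given $c$ this holds for $O(h)$ networks. Finally, $\J_*$ contributes $O(1)$. So $[c,2c]$ contains $\tO(1)$ budgets.

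\begin{lemma}\label{lem:feed}
Fix the history and the wires of index $0$. Handing $k$ tickets of a class of scale $i$ to a network of unit $U$ has expected cost $\tO(L)(k2^i+U)$, including all drains and flushes that result.
\end{lemma}
\begin{proof}
Give each batch the \emph{nominal volume} $U$. By Lemma~\ref{lem:link}, \eqref{eq:push} with $\lambda=Rd$, and \eqref{eq:tel}, doing or undoing a batch has expected cost $\tO(L)U$.

The batches that enter a network are determined by the counters of networks of smaller index, and so are independent of its own counter. Hence entering batches of nominal volume $\nu$ cause $\nu/2^b$ drains in expectation. A drain undoes nominal volume at most $2^b$. Every network or vault that receives its tickets has unit $2^b/P$. With one incomplete batch per class, the drain passes on nominal volume at most $(1+L^2/P)2^b$.

Each drain passes tickets to the next index or to a vault, so a chain of drains has length $O(\log L)$. Along it, the expected nominal volume stays $O(k2^i+U)$. Arrivals at vaults are covered by \eqref{eq:vault}.
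\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Fix an update, of an object $x$. All levels and networks are rebuilt at every $(2^L/\kappa)$-tick, so only the last $2^L$ updates matter. By a union bound, all the events stated to hold w.h.p.\ hold together w.h.p. No update costs more than $2^{L+1}$, so their failure contributes $o(1)$ to the expectation.

Deleting a wire object of a network that is not renewed costs at most $P^6\mu(x)$ in expectation. A ticket that is not admitted costs $\tO(L)P^3\mu(x)$, by Lemma~\ref{lem:feed}. By Lemma~\ref{lem:rare}, these two cases contribute $O(\mu(x))$.

For the remaining cost, fix the history. Let $\mathcal H$ be the sum of the periods of the alarms that fire. Rewriting the segments in part 2 costs $\tO(2^{j^*})$. Dismantling and rebuilding a renewed network, twins included, costs $O(2^bP^2)=O(2^{j^*}/P^2)$.

By Lemma~\ref{lem:inv}(a) and the choice of $\beta$ and $\rho$, the objects that are removed, released or set aside have volume
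\[
O\bigl(\mu(x)+\mathcal H\log L+2^{j^*}L\log L/P\bigr).
\]
By Proposition~\ref{prop:jin}, Lemmas~\ref{lem:link} and~\ref{lem:feed}, and \eqref{eq:vault}, these objects and $x$ cost $\tO(L)$ per unit of volume, apart from one incomplete batch per class. Such a batch follows a renewed network or a peel by a network of index $0$. In both cases its unit is at most $2^{j^*}/P$. The expected cost given the history is therefore
\[
\tO\bigl(2^{j^*}+L\mu(x)+L\mathcal H\bigr).
\]

The update feeds $O(\log^2L)$ of the $O(L\log L)$ alarms, so Lemma~\ref{lem:alarm} gives $\Ex\,\mathcal H=\tO(\mu(x))$. If $j^*$ is determined by an alarm, then $2^{j^*}\le KR\,\mathcal H$. Ticks contribute at most $\sum_{j=0}^L2^j\cdot\kappa\mu(x)/2^j$ to $\Ex\,2^{j^*}$. Thus $\Ex\,2^{j^*}=\tO(L)\mu(x)$, and the expected cost of the update is $\tO(L)\mu(x)$.
\end{proof}

\section{Conclusion and open questions}\label{sec:open}

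Together with Jin's lower bound, Theorem~\ref{thm:main} shows that the optimal worst-case expected overhead is $(\log\eps^{-1})^{1+o(1)}$.

\paragraph*{The exact bound.}
Is the answer $\Theta(\log\eps^{-1})$? Tuning our parameters would not show this. A hole may visit $\Theta(\log L)$ networks, and our construction spends order $L$ on it in each.

\paragraph*{Running time.}
Our allocator evaluates entropies and maximizes over all subsets of the objects. We do not know whether near-logarithmic overhead can be achieved with a comparable amount of computation.

\end{document}
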